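# Approximate Shortest Paths in MPC and Streaming via Multilevel Hitting Sets

Claude

*Autonomous unpublished manuscript*

## Abstract

We give the first algorithms that approximate single-source shortest paths (SSSP) within a constant factor in a sublogarithmic number of MPC rounds with *near-linear total space*. The same method determines the pass complexity of the problem in the semi-streaming model. For weighted undirected graphs and any constant $\varepsilon>0$, we prove the following.

1. In MPC, $(1+\varepsilon)$-approximate SSSP takes $O(\log n/\log\log n)$ rounds with $\tilde O(m+n)$ total space. The algorithm is randomized and needs only one machine with near-linear memory.
2. In the semi-streaming model, $(1+\varepsilon)$-approximate SSSP takes $O(\log n/\log\log n)$ passes, deterministically. This matches the lower bound of Assadi, Hoppenworth, and Sundaresan and closes the quadratic gap left by their work.
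3. In near-linear MPC, $O(1)$-approximate SSSP takes $O(k+\log\log n)$ deterministic rounds with $\tilde O(m+n^{1+1/k})$ total space, for every $k$. The approximation factor does not depend on $k$.

The main tool is a hitting set that works at all levels of a spanner hierarchy at once. If a distance function satisfies the triangle inequality on the spanner and the hitting set, then the fraction of edges on which it violates the inequality by a factor $t$ is exponentially small in $t$.

## 1 Introduction

The massively parallel computation (MPC) model [KSV10] describes machines that share a large input and exchange messages in synchronous rounds. An algorithm is measured by its rounds, its local space per machine, and its total space. For a graph with $n$ vertices and $m$ edges, the *near-linear* model allows $\tilde O(n)$ words per machine. The *heterogeneous* model [FHO22] allows this on one machine and gives the others $O(n^\delta)$ words, for a constant $\delta>0$. In both models the target for total space is $\tilde O(m+n)$.

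**Distance computation in MPC.** Spanners give an $O(\log n)$-approximation of all distances in constant rounds [DFKL21]. Cho, Dory, Maus, and de Vos [CDMV26] achieve this deterministically with linear total space.

Constant approximations are also known in sublogarithmic rounds, but with a polynomial space overhead. Dory and Matar [DM24] compute $(1+\varepsilon)$-approximate SSSP in unweighted graphs in $\mathrm{poly}(\log\log n)$ rounds, and [CDMV26] derandomize their algorithm. Its total space is $\tilde O((m+n^{1+\rho})n^\rho)$, and its round complexity is exponential in $1/\rho$. Chang and Quek [CQ26] handle weighted graphs with $\tilde O(m+n^{1+\rho})$ total space and approximation factor $O(1/\rho^2)$. Neither bound remains useful when $n^\rho$ is polylogarithmic.

**Semi-streaming algorithms.** A semi-streaming algorithm [FKMSZ05] makes passes over the edges with $\tilde O(n)$ words of memory. Becker, Forster, Karrenbauer, and Lenzen [BFKL21] solved $(1+\varepsilon)$-approximate SSSP in polylogarithmically many passes. Assadi, Hoppenworth, and Sundaresan [AHS26] reduced this to $O((\log n/\log\log n)^2/\varepsilon)$ passes. They also proved that every randomized semi-streaming algorithm needs $\Omega(\log n/\log\log n)$ passes to approximate an $s$–$t$ distance within any constant factor. To our knowledge, simulating their algorithm was also the fastest way to obtain a constant approximation in MPC with near-linear total space.

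| Model | Approximation | Rounds or passes | Total space | Randomness | Reference |
|---|---|---|---|---|---|
| Heterogeneous MPC | $1+\varepsilon$ (unweighted) | $\mathrm{poly}(\log\log n)$ | $\tilde O((m+n^{1+\rho})n^\rho)$ | Deterministic | [CDMV26] |
| Near-linear MPC | $O(1/\rho^2)$ | $O(\log\log n)$ | $\tilde O(m+n^{1+\rho})$ | Randomized | [CQ26] |
| Heterogeneous MPC | $1+\varepsilon$ | $O(\Lambda)$ | $\tilde O(m+n)$ | Randomized | Theorem 1.1 |
| Near-linear MPC | $5+\varepsilon$ | $O(\Lambda)$ | $\tilde O(m+n)$ | Deterministic | Theorem 1.3 |
| Near-linear MPC | $O(1)$ | $O(\log\log n)$ | $\tilde O(m)+n^{1+o(1)}$ | Deterministic | Theorem 1.3 |
| Streaming | $1+\varepsilon$ | $O(\Lambda^2)$ | $\tilde O(n)$ | Deterministic | [AHS26] |
| Streaming | any constant | $\Omega(\Lambda)$ | $\tilde O(n)$ | Randomized | [AHS26] |
| Streaming | $1+\varepsilon$ | $O(\Lambda)$ | $\tilde O(n)$ | Deterministic | Theorem 1.2 |

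*Table 1: Approximate SSSP for constant $\varepsilon$ and $\rho$, where $\Lambda=\log n/\log\log n$.*

**Question 1.** *Can shortest paths be approximated within a constant factor in a sublogarithmic number of rounds, or passes, without a polynomial overhead in space?*

### 1.1 Contributions on Distance Problems

We answer Question 1 positively in both models. All graphs are undirected with positive, polynomially bounded integer lengths, and $k\ge1$ is an arbitrary integer.

**Heterogeneous MPC (Section 5).**

**Theorem 1.1.** *A $(1+\varepsilon)$-approximate shortest path tree can be computed with high probability in $O(k/\varepsilon)$ MPC rounds. The algorithm uses one machine with $\tilde O(n^{1+1/k}/\varepsilon)$ words, further machines with $O(n^\delta)$ words, and $\tilde O(m+n^{1+1/k}/\varepsilon)$ total space.*

For $k=\lceil\log n/\log\log n\rceil$ we have $n^{1/k}\le\log n$. For constant $\varepsilon$, the space is then near-linear and the number of rounds is sublogarithmic.

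**Streaming (Section 5).**

**Theorem 1.2.** *A $(1+\varepsilon)$-approximate shortest path tree can be computed deterministically in $O(k/\varepsilon)$ passes with $\tilde O(n^{1+1/k}/\varepsilon^2)$ space. With randomization, $\tilde O(n^{1+1/k}/\varepsilon)$ space suffices.*

Together with the lower bound of [AHS26], this shows that **for every constant $c>1$, the semi-streaming pass complexity of $c$-approximate SSSP is $\Theta(\log n/\log\log n)$**, with or without randomization. Theorems 1.1 and 1.2 also hold for $(1+\varepsilon)$-approximate transshipment.

**Deterministic MPC (Section 6).**

**Theorem 1.3.** *There are deterministic MPC algorithms with $\tilde O(m+n^{1+1/k})$ total space that compute:*

1. *a $(5+\varepsilon)$-approximate shortest path tree in $O(k)$ rounds with $\tilde O(n^{1+1/k})$ local space, for any constant $\varepsilon>0$;*
2. *$84$-approximate distances from a source in $O(k+\log\log n)$ rounds with $\tilde O(n)$ local space.*

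**Limitations.** Optimality is claimed only in the streaming model. We do not obtain the factor $1+\varepsilon$ deterministically in MPC. The deterministic algorithms use an exhaustive local search, which respects the space bounds but takes exponential time. The randomized algorithms run in polynomial time.

### 1.2 A Glimpse at the Techniques

We use the reweighting framework of [AHS26]. It repeatedly solves the problem on a sample of the edges and raises the *importance* of each edge on which the computed distances violate the triangle inequality. We raise the importance exponentially in the *size* of the violation. This is affordable only if large violations are exponentially rare, and our hitting sets guarantee that they are.

### 1.3 Contribution on Hitting Sets

**Theorem 1.4.** *Let $G=(V,E,\ell)$ have lengths at most $W$, let $q:E\to\mathbb R_{>0}$, and let $D\ge2$ be an integer. There is a set $S$ of $\tilde O(nD^4)$ edges with the following property. If $\varphi:V\to\{0,\dots,nW\}$ satisfies $|\varphi(u)-\varphi(v)|\le\ell(uv)$ for all $uv\in S$, then for every integer $t\ge0$,*
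$$q\big(\{uv\in E:|\varphi(u)-\varphi(v)|>(1+8t)\,\ell(uv)\}\big)\le D^{-2t-1}q(E).$$

**Comparison to prior work.** The case $t=0$ is a standard sampling bound. For $t$ above a constant multiple of $\log_D n$, a spanner already makes the set empty. These are the two facts used in [AHS26]. The new statement is the exponential decay between them.

## 2 Technical Overview

### 2.1 Reweighting in a Nutshell

Assume unit lengths, and let $D=n^{\Theta(1/k)}$. The algorithm of [AHS26] stores an $O(k)$-spanner. In iteration $r$ it adds $\tilde O(nD)$ edges, sampled by importance, and computes the distances $\varphi_r$ from the source. The violated edges carry at most about a $1/D$ fraction of the importance. Their importance can therefore be multiplied by about $D$ with little effect on the total.

It follows that each edge is violated only $O(k)$ times. The spanner bounds each violation by $O(k)$. Hence the average of the $\varphi_r$ nearly satisfies every triangle inequality after $O(k^2/\varepsilon)$ iterations.

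### 2.2 Large Violations Are Rare

In the Baswana–Sen construction [BS07], an edge has stretch above $2t$ only if both endpoints belong to clusters of level $t$. These clusters have radius $t$, and there are only $n/D^{\Theta(t)}$ of them. So whether an edge is violated by more than $\Theta(t)$ can be read off from the values of $\varphi_r$ on the level-$t$ *centers*.

This restriction of $\varphi_r$ has a description that is shorter by a factor $D^{\Theta(t)}$. A sample of the same size therefore controls these violations at an importance threshold that is smaller by a factor $D^{\Theta(t)}$. We can afford to multiply their importance by $D^{t}$. Now the *sum* of the violations of each edge is $O(k)$, and $O(k/\varepsilon)$ iterations suffice.

### 2.3 Deterministic Algorithms

The samples can be computed deterministically by merging summaries along a tree. In a stream, the depth of this tree costs no passes. In MPC it costs rounds, so we first contract vertices of degree about $K$ into stars. The summaries then shrink by a factor $K^{\Omega(1)}$ while the edges occupy only $K^{O(1)}$ machines, and the tree has constant depth. The contraction causes the factor $5$.

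### 2.4 Further Related Work

Iterative reweighting of sampled constraints goes back to Clarkson [Cla95] and was applied to streaming matching by Assadi [Ass24]. At each single level, our hitting sets are $\varepsilon$-nets in the sense of Haussler and Welzl [HW87]. Their deterministic construction is the merge-and-reduce method [Mat95]. Star contraction by degree classes is used for spanners in [DFKL21, CDMV26]. Section 6.2 follows the nearest-neighbor and skeleton constructions of Bui, Chandra, Chang, Dory, and Leitersdorf [BCCDL24], which [CQ26] adapt to MPC.

**Outline.** Section 3 fixes notation. Section 4 develops the hitting sets. Section 5 proves Theorems 1.1 and 1.2, and Section 6 proves Theorem 1.3.

## 3 Graphs, Models, and Primitives

**Graphs.** The input is a simple graph $G=(V,E,\ell)$ with lengths in $\{1,\dots,W\}$, where $W\le\mathrm{poly}(n)$. We assume that $n$ is large and $1/\mathrm{poly}(n)\le\varepsilon\le1$. The notation $\tilde O$ hides factors polylogarithmic in $n$. We take $G$ to be connected. This loses nothing, because the subgraphs on which we solve the problem have the same components as $G$.

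A spanning tree $T$ is a *$c$-approximate shortest path tree* from $s$ if $d_T(s,v)\le c\,d_G(s,v)$ for all $v$.

A *potential* is a function $\varphi$ from vertices to $\{0,\dots,nW\}$. Its *gap* on an edge $e=uv$ is $\nabla\varphi(e)=|\varphi(u)-\varphi(v)|$. It is *feasible* on an edge set $S$ if $\nabla\varphi(e)\le\ell(e)$ for every $e\in S$.

In *transshipment* we are given polynomially bounded integer demands $b$ with $\sum_v b_v=0$. We seek a flow $x$ that meets them and minimizes $\sum_e\ell(e)|x_e|$. By duality, the optimum equals the maximum of $b^\top\varphi$ over real functions $\varphi$ with $\nabla\varphi\le\ell$. By total unimodularity, and after a shift, the maximum is attained by a potential.

**Models.** A word has $O(\log n)$ bits. In each MPC round, a machine sends and receives at most as many words as it can store. Sorting and prefix sums take $O(1)$ deterministic rounds with linear total space when machines have $n^{\Omega(1)}$ words [GSZ11]. Consequently, a large machine can do each of the following in $O(1)$ rounds:

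- collect any marked set of records that fits in its memory;
- tell every edge the entries of its endpoints in a table indexed by vertices.

In the streaming model, the edges arrive in arbitrary order in every pass.

**Cited algorithms.** The following results are used only in Section 6.

**Lemma 3.1 ([CDMV26]).** *Both tasks below take $O(1)$ deterministic MPC rounds, with $O(n)$ local space and total space linear in $n$ plus the input size.*

1. *Given at most $n$ subsets of $V$, each of size at least $K$, compute a hitting set of size $O(n/K^{0.99})$.*
2. *Given a weighted graph, compute an $O(\log n)$-spanner with $O(n)$ edges.*

## 4 Multilevel Hitting Sets

Throughout this section, $F$ is the edge set of a multigraph on a set $X$ of $N\le n$ vertices. We assume $|F|\le n^2$ and that all lengths lie in $[w/2,w]$. Fix an integer $D\ge2$ and let $L=\lfloor\frac14\log_D N\rfloor+1$.

### 4.1 The Hierarchy

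We use a deterministic variant of the clustering of [BS07].

**Lemma 4.1.** *There are an edge set $H\subseteq F$ of size $\tilde O(ND^4)$, vertex sets $X=X_0\supseteq\dots\supseteq X_L=\emptyset$, center sets $A_t\subseteq X$, and maps $c_t:X_t\to A_t$ with the following properties. Here $F_t$ denotes the edges with both endpoints in $X_t$.*

1. *$|A_t|\le N/D^{4t}$.*
2. *Every $v\in X_t$ is joined to $c_t(v)$ by a path of at most $t$ edges of $H$.*
3. *The endpoints of every edge of $F\setminus F_t$ are joined by a path of at most $2t-1$ edges of $H$.*

*They can be computed deterministically in $L$ passes with $\tilde O(ND^4)$ space. They can also be computed in $O(L)$ MPC rounds, using one machine of that size and $\tilde O(|F|)$ further space.*

*Proof.* Start with $A_0=X$, $c_0(v)=v$, and $H=\emptyset$. Let $p=\lceil D^4(1+\ln N)\rceil$.

Given level $t$, each $v\in X_t$ lists $p$ distinct values $c_t(u)$ with $uv\in F_t$, or all such values if there are fewer. It records one witness edge for each listed value.

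If $v$ lists fewer than $p$ values, add all its witness edges to $H$. Let $X_{t+1}$ consist of the remaining vertices of $X_t$, and let $A_{t+1}\subseteq A_t$ be a greedy hitting set of their lists. For each $v\in X_{t+1}$, choose $c_{t+1}(v)\in A_{t+1}$ from its list and add the corresponding witness edge to $H$.

Each greedy choice hits at least a $p/|A_t|$ fraction of the lists not yet hit. If $X_{t+1}\ne\emptyset$, then $p\le|A_t|$, and so
$$|A_{t+1}|\le\frac{|A_t|}{p}\ln N+1\le\frac{|A_t|}{p}(1+\ln N)\le\frac{|A_t|}{D^4}.$$
Otherwise $A_{t+1}$ is empty. This proves Property 1. In particular $|A_L|<1$, so $X_L=\emptyset$. Each level adds at most $Np$ edges to $H$. Property 2 follows by induction, using the witness edge of $v$.

For Property 3, let $uv\in F_j\setminus F_{j+1}$ with $j<t$, and say $v\notin X_{j+1}$. Then $H$ contains an edge $vu'$ with $c_j(u')=c_j(u)$. By Property 2, $H$ joins $v$ to $u$ with at most $2j+1\le2t-1$ edges.

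In a stream, the lists of one level are collected in one pass. In MPC, sort the records $(v,c_t(u),uv)$ and keep one record for each pair $(v,c_t(u))$. Send the first $p$ records of each $v$ to the large machine. It computes level $t+1$ and reports the new centers to the edges. ∎

### 4.2 The Tail Bound

For $0\le t<L$ and a function $f:A_t\to\{0,\dots,nW\}$, define the *level-$t$ range*
$$\Gamma_t(f)=\big\{e=uv\in F_t:\ |f(c_t(u))-f(c_t(v))|>\ell(e)+2tw\big\}.$$
Set
$$\eta_t=\frac{\varepsilon}{2D^{2t+1}}.$$

**Definition 4.2.** Let $q:F\to\mathbb R_{>0}$. A set $Q\subseteq F$ is a *multilevel hitting set* for $q$ if, for every $t<L$, it intersects every level-$t$ range $\Gamma$ with $q(\Gamma)>\eta_t\,q(F)$.

**Lemma 4.3.** *Let $Q$ be a multilevel hitting set for $q$, and let $\varphi$ be a potential that is feasible on $H\cup Q$. Then for every integer $t\ge0$,*
$$q\big(\{e\in F:\nabla\varphi(e)>\ell(e)+4tw\}\big)\le\eta_t\,q(F).$$

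*Proof.* By Property 3 and $F_L=\emptyset$, every edge has gap at most $(2L-1)w$. So the set is empty when $t\ge L$.

Let $t<L$, and let $f$ be the restriction of $\varphi$ to $A_t$. By Property 2, every $v\in X_t$ satisfies $|\varphi(v)-f(c_t(v))|\le tw$. Thus every edge $e=uv\in F_t$ satisfies
$$\Big|\,\nabla\varphi(e)-|f(c_t(u))-f(c_t(v))|\,\Big|\le2tw.\tag{1}$$

Every edge of $Q$ has gap at most its length, so by (1) it lies outside $\Gamma_t(f)$. By Definition 4.2, $q(\Gamma_t(f))\le\eta_tq(F)$.

Now suppose $\nabla\varphi(e)>\ell(e)+4tw$. Then $e\in F_t$, because otherwise Property 3 bounds its gap by $(2t-1)w$. By (1), $e\in\Gamma_t(f)$. ∎

### 4.3 Reweighting

**Algorithm 1.** Compute the hierarchy and set $q_1(e)=1$ for all $e\in F$. For $r=1,\dots,R$:

1. Compute a multilevel hitting set $Q_r$ for $q_r$.
2. Receive any potential $\varphi_r$ that is feasible on $H\cup Q_r$.
3. For each edge $e$, let $z_r(e)$ be the least integer $z\ge0$ with $\nabla\varphi_r(e)\le\ell(e)+4zw$. Set $q_{r+1}(e)=q_r(e)\,D^{z_r(e)}$.

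The potential in Step 2 may depend arbitrarily on everything computed so far.

**Lemma 4.4.** *If $R\ge\log_D(n^2)/\varepsilon$, then every $e\in F$ satisfies*
$$\frac1R\sum_{r=1}^R\nabla\varphi_r(e)\le(1+20\varepsilon)\,\ell(e).$$

*Proof.* An edge with $z_r(e)=t+1$ has gap greater than $\ell(e)+4tw$. By Lemma 4.3,
$$q_{r+1}(F)-q_r(F)\le\sum_{t\ge0}D^{t+1}\eta_t\,q_r(F)=\frac\varepsilon2\sum_{t\ge0}D^{-t}q_r(F)\le\varepsilon\,q_r(F).$$
Hence $q_{R+1}(F)\le n^2(1+\varepsilon)^R$.

Fix $e$ and let $Z=\sum_rz_r(e)$. Since $D^Z=q_{R+1}(e)\le q_{R+1}(F)$, we get
$$Z\le\log_D(n^2)+R\log_2(1+\varepsilon)\le\tfrac52\varepsilon R.$$
Finally, $w\le2\ell(e)$ gives $\nabla\varphi_r(e)\le(1+8z_r(e))\,\ell(e)$. Averaging over $r$ proves the lemma. ∎

We always have $\varepsilon R=O(\log n)$. The importances are then polynomially bounded integers and fit in $O(1)$ words.

### 4.4 Computing the Hitting Sets

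We treat the levels separately and take the union of the results. Levels with $A_t=\emptyset$ have no edges and are skipped. Level $t$ has at most $2^{\beta_t}$ ranges, where $\beta_t=|A_t|\lceil\log_2(nW+1)\rceil$. By Property 1,
$$\beta_t/\eta_t=\tilde O(ND/\varepsilon),\qquad \beta_t/\eta_t^2=\tilde O(ND^2/\varepsilon^2).\tag{2}$$
These bounds do not depend on $t$.

**Lemma 4.5 (Random sampling).** *Let $C$ be a large constant and $s_t=(\beta_t+C\ln n)/\eta_t$. For each $t$, select every $e\in F_t$ independently with probability $\min\{1,s_tq(e)/q(F)\}$. With high probability, the selected edges form a multilevel hitting set of size $\tilde O(ND/\varepsilon)$.*

*Proof.* Consider a level-$t$ range $\Gamma$ with $q(\Gamma)>\eta_tq(F)$. Either it contains an edge selected with probability $1$, or it is missed with probability at most
$$\exp(-s_tq(\Gamma)/q(F))\le 2^{-\beta_t}n^{-C}.$$
Take a union bound over ranges and levels. The size bound follows from (2) and a Chernoff bound. ∎

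*Proof of Theorem 1.4.* Split $E$ into $O(\log n)$ classes with lengths in $(2^{i-1},2^i]$. For each class, take $H\cup Q$ from Lemmas 4.1 and 4.5 with $\varepsilon=1$. Since $(1+8t)\ell(e)\ge\ell(e)+4tw$, summing Lemma 4.3 over the classes gives the claim. ∎

For the deterministic construction, fix a level $t$. A *$\gamma$-summary* of a weighted multiset $P$ of edges is a weighted multiset of edges from $P$ with two properties. It has the same total weight $q(P)$, and it preserves the weight of every level-$t$ range up to an additive $\gamma\,q(P)$. An $\eta_t$-summary of $F_t$ intersects every range that Definition 4.2 requires at level $t$.

**Lemma 4.6 (Summaries).**

1. *Every $P$ has a $\gamma$-summary consisting of $s=\lceil\beta_t/\gamma^2\rceil$ edges of equal weight. It can be found deterministically in $O(|P|+s)$ words.*
2. *The union of $\gamma$-summaries of disjoint sets is a $\gamma$-summary of their union.*
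3. *A $\gamma'$-summary of a $\gamma$-summary of $P$ is a $(\gamma+\gamma')$-summary of $P$.*

*Proof.* Draw $s$ edges independently in proportion to their weights, and give each weight $q(P)/s$. By Hoeffding's inequality and a union bound, this fails with probability at most $2^{\beta_t+1}e^{-2\gamma^2s}<1$. So a summary exists. To find one, enumerate the $s$-tuples of edges and test each against all functions $f$, one at a time. Parts 2 and 3 follow by adding the errors. ∎

**Corollary 4.7.** *If $q(e)$ can be evaluated when $e$ arrives, then a multilevel hitting set can be computed deterministically in one pass with $\tilde O(ND^2/\varepsilon^2)$ additional space.*

*Proof.* Let $h=\lceil\log_2 n^2\rceil+1$. At level $t$, use $\gamma=\eta_t/h$ and the corresponding size $s$ from Lemma 4.6. Summarize each block of at most $s$ consecutive edges of $F_t$, and give the result rank $1$. Whenever two stored summaries have the same rank $j$, replace them by a $\gamma$-summary of their union, of rank $j+1$.

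A summary of rank $j$ has error at most $j\gamma$, and no rank exceeds $h$. At the end, the union of the at most $h$ stored summaries is an $\eta_t$-summary of $F_t$. The space bound follows from (2). ∎

## 5 Application I: $(1+\varepsilon)$-Approximation in MPC and Streaming

The following lemma turns the conclusion of Lemma 4.4 into a solution. Its first part is the averaging argument of [AHS26].

**Lemma 5.1.** *Let $G_1,\dots,G_R$ be connected spanning subgraphs of $G$. Let $\varphi_1,\dots,\varphi_R$ be potentials with $\frac1R\sum_r\nabla\varphi_r(e)\le c\,\ell(e)$ for every $e\in E$.*

1. *Suppose $\varphi_r=d_{G_r}(s,\cdot)$, with shortest path tree $T_r$. Then a shortest path tree $T$ of $\bigcup_rT_r$ is a $c$-approximate shortest path tree of $G$.*
2. *Suppose $\varphi_r$ is an optimal dual solution for transshipment in $G_r$. Then the cheapest of the optimal flows in the graphs $G_r$ is a $c$-approximation in $G$.*

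*Proof.* Let $\bar\varphi=\frac1R\sum_r\varphi_r$. Its gap on every edge $e$ is at most $c\,\ell(e)$.

For Part 1, sum these gaps along a shortest $s$–$v$ path in $G$. Since $\bar\varphi(s)=0$,
$$d_T(s,v)\le\min_r\varphi_r(v)\le\bar\varphi(v)\le c\,d_G(s,v).$$

For Part 2, $\bar\varphi/c$ is dual feasible in $G$. Therefore $\min_r\mathrm{OPT}(G_r)\le b^\top\bar\varphi\le c\cdot\mathrm{OPT}(G)$. ∎

**The algorithm.** Set
$$D=\max\{2,\lfloor n^{1/(4k)}\rfloor\},\qquad R=\lceil\log_D(n^2)/\varepsilon\rceil.$$
Then $D^4=O(n^{1/k})$, $L=O(k)$, and $R=O(k/\varepsilon)$.

Split $E$ into $O(\log n)$ classes with lengths in $(2^{i-1},2^i]$. Run Algorithm 1 on all classes simultaneously. In iteration $r$, let $G_r$ be the union of the sets $H\cup Q_r$ over all classes. It is connected by Property 3 of Lemma 4.1.

Solve the problem exactly on $G_r$, and give the resulting potential $\varphi_r$ to every class. This potential is feasible on $G_r$, as Step 2 requires. Lemmas 4.4 and 5.1 yield a $(1+20\varepsilon)$-approximation, and replacing $\varepsilon$ by $\varepsilon/20$ gives the claimed factor. It remains to implement the algorithm.

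*Proof of Theorem 1.1.* The hierarchies take $O(k)$ rounds by Lemma 4.1. Each edge is stored on a small machine together with its importance and the levels to which it belongs.

In one iteration, prefix sums give the total importance of each class. The edges then sample themselves as in Lemma 4.5. The large machine collects the sample, computes $\varphi_r$, and reports its values to the edges, which update their importances. This takes $O(1)$ rounds.

With high probability, the sampling succeeds in all iterations. The large machine stores the hierarchies, the current sample, and the $R$ trees or the best flow so far. These occupy $\tilde O(n^{1+1/k}/\varepsilon)$ words, since $R=O(\log n/\varepsilon)$. The other machines hold $\tilde O(m+n)$ words in total. ∎

*Proof of Theorem 1.2.* The hierarchies take $O(k)$ passes. We store all previous potentials and trees, which takes $O(nR)=\tilde O(n/\varepsilon)$ words. From the potentials we can evaluate $q_r(e)$ whenever $e$ arrives.

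By Corollary 4.7, an iteration takes one deterministic pass and $\tilde O(n^{1+1/k}/\varepsilon^2)$ space. With randomization we use two passes per iteration. The first computes the total importance of each class, and the second samples as in Lemma 4.5. ∎

## 6 Application II: Deterministic MPC Algorithms

### 6.1 A $(5+\varepsilon)$-Approximation

*Proof of Theorem 1.3, Part 1.* Let $K_0=\lceil\max\{n^{1/k},\log^Cn\}\rceil$ for a sufficiently large constant $C$.

**Length and degree classes.** Split $E$ into $O(\log n)$ classes, so that lengths within a class differ by a factor of at most $1+\varepsilon$. Fix a class and let $w$ be its largest length. Degrees and neighborhoods below refer to this class. The *degree of an edge* is the smaller of the degrees of its endpoints.

There are at most $nK_0$ edges of degree below $K_0$. We include them in every $G_r$. For each $K\in\{K_0,K_0^2,K_0^4,\dots\}$ with $K\le n$, let $E_K$ contain the edges with degree in $[K,K^2)$. Then $|E_K|\le nK^2$.

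**Contraction.** Use Lemma 3.1 to find a set $Y$ of $N=O(n/K^{0.99})$ vertices that hits every neighborhood of size at least $K$. Each vertex $v$ of degree at least $K$ chooses a neighbor $y(v)\in Y$. We include the *star edge* between $v$ and $y(v)$ in every $G_r$.

Map each $e=uv\in E_K$ to an edge $e'$ between $y(u)$ and $y(v)$, of length $\ell(e)+2w$. Loops are discarded, as their gap is always zero. The images form a multigraph on $Y$ with lengths in $[3w/2,3w]$. A potential that is feasible on $e$ and on the star edges is feasible on $e'$.

**Reweighting.** Run Algorithm 1 on this multigraph with $D=\lfloor K^{1/10}\rfloor$. Do this for all length and degree classes simultaneously. Since $\log_Dn=O(k)$ in each of them, a common value $R=O(k)$ satisfies Lemma 4.4.

In iteration $r$, add the preimages of all sets $H\cup Q_r$ to $G_r$. This graph is connected by Property 3 of Lemma 4.1. Let $\varphi_r=d_{G_r}(s,\cdot)$.

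For $e\in E_K$, the star edges give $\nabla\varphi_r(e)\le2w+\nabla\varphi_r(e')$. Hence
$$\frac1R\sum_r\nabla\varphi_r(e)\le2w+(1+20\varepsilon)(\ell(e)+2w)\le(5+O(\varepsilon))\,\ell(e).$$
On edges of degree below $K_0$, every $\varphi_r$ is feasible. Lemma 5.1 and a rescaling of $\varepsilon$ give the approximation factor.

**Round and space complexity.** The hierarchies take $O(k)$ rounds. Each has size $\tilde O(ND^4)=\tilde O(n/K^{0.59})$. It remains to compute $Q_r$ in constant rounds.

Fix a level $t$ and set $\gamma=\eta_t/6$. By (2), a $\gamma$-summary has size
$$\tilde O(ND^2)=\tilde O(n/K^{0.79})\le n/\sqrt K,$$
where the inequality holds by the choice of $C$. Split the edges of level $t$ into at most $K^2$ blocks of at most $n$ edges, and summarize each block on one machine. Then repeatedly gather $\lfloor\sqrt K\rfloor$ summaries on one machine and summarize their union. After five such steps, one summary remains. By Lemma 4.6, it is an $\eta_t$-summary.

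There are polylogarithmically many combinations of length class, degree class, and level. We process them in parallel with $\tilde O(m+n)$ total space. Each $G_r$ has $\tilde O(nK_0)=\tilde O(n^{1+1/k})$ edges and fits on one machine. ∎

### 6.2 Near-Linear Local Space

We first reduce the number of vertices, following [BCCDL24], and then apply Part 1. We include proofs because we need neighborhoods of subpolynomial size.

Let $K=\lceil n^{1/(2k)}\rceil$ and write $d=d_G$. Let $\lambda(v)$ be the distance from $v$ to its $(K+1)$-st closest vertex, counting $v$ itself. Let $B(v)=\{u:d(v,u)<\lambda(v)\}$. Then
$$|B(v)|\le K,\qquad|\lambda(u)-\lambda(v)|\le d(u,v).\tag{3}$$

**Lemma 6.1.** *In $O(\log\log n)$ deterministic rounds, with $O(n)$ local space and $O(m+nK^2)$ total space, we can compute for every $v$ the value $\lambda(v)$, the distances to $B(v)$, and a list of $K+1$ vertices within distance $\lambda(v)$.*

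*Proof.* Compute a spanner with $O(n)$ edges and stretch $a=O(\log n)$ by Lemma 3.1, and copy it to $K$ machines. They compute, for every $v$, the set $U(v)$ of its $K$ closest vertices in the spanner.

This set contains every $u$ with $d(v,u)<\lambda(v)/a$. Indeed, such vertices have spanner distance below $\lambda(v)$, and at most $K$ vertices do.

For each $v$, gather the $K$ lightest edges at every vertex of $U(v)$. Add a directed shortcut from $v$ to each $u\in U(v)$, whose length is their distance in the gathered edges. A shortest path from $v$ to a vertex of $B(v)$ leaves each vertex through one of its $K$ lightest edges, since otherwise $|B(v)|>K$. So the shortcut is exact whenever $d(v,u)<\lambda(v)/a$.

Consider a shortest path from $v$ to some $u$ with $d(v,u)\le\lambda(v)$. By (3), every vertex $x$ on it has $\lambda(x)\ge d(x,u)$. One shortcut and one edge therefore advance from $x$ by at least $d(x,u)/a$. Thus, with the shortcuts, $u$ is reached at its exact distance within $O(a\log(nW))$ hops.

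Let $d_j(v,u)$ denote the distance using at most $2^j$ hops. We maintain for each $v$ a list of at most $K+1$ distinct vertices, each with an upper bound on its distance from $v$. The invariant is that, for every $u$, one of the following holds:

- $u$ is listed with estimate at most $d_j(v,u)$; or
- $K+1$ vertices are listed with estimates at most $d_j(v,u)$.

Here we only consider $u$ with finite $d_j(v,u)$. For $j=0$, list $v$ and its $K$ closest out-neighbors. To pass from $j$ to $j+1$, let $v$ fetch the lists of its listed vertices, add the estimates, and keep the best $K+1$ vertices.

To verify the invariant, split a path of at most $2^{j+1}$ hops from $v$ to $u$ at a middle vertex $x$. If the second alternative holds for $(v,x)$, it persists for $(v,u)$. Otherwise $v$ fetches the list of $x$, and the alternative that holds for $(x,u)$ supplies either $u$ or $K+1$ candidates with small enough estimates. Truncating to the best $K+1$ preserves the invariant.

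Each step takes $O(1)$ rounds and $O(nK^2)$ space. After $O(\log\log n)$ steps, the list of $v$ has $K+1$ entries with estimates at most $\lambda(v)$. It contains $B(v)$ with exact distances, and its largest estimate equals $\lambda(v)$. ∎

*Proof of Theorem 1.3, Part 2.* By Lemma 3.1, compute a set $Y$ of $O(n/K^{0.99})$ vertices that hits all lists from Lemma 6.1. Add the source $s$ to $Y$. Assign to each $v$ a vertex $y(v)\in Y$ from its list, with $y(s)=s$.

**The skeleton.** Define a graph $G'$ on $Y$ as follows.

- For every edge $uv\in E$, join $y(u)$ and $y(v)$ with length $\lambda(u)+\ell(uv)+\lambda(v)$.
- For every $u$ and $v\in B(u)$, join $y(u)$ and $y(v)$ with length $\lambda(u)+d(u,v)+\lambda(v)$.

Discard loops and keep only the shortest of parallel edges. Then $G'$ has $O(m+nK)$ edges, and its distances are at least those of $G$.

Apply Part 1 to $G'$ with parameter $3k$ and $\varepsilon=1$, using $N=\Theta(n/K^{0.99})$ as the bound on its number of vertices. Since $N^{1+1/(3k)}=O(n)$, this takes $O(k)$ rounds with $\tilde O(n)$ local space. It gives $6$-approximate distances $\tilde d(s,\cdot)$ in $G'$. For $v\in B(s)$, output the exact distance. For any other $v$, output $\tilde d(s,y(v))+\lambda(v)$.

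**Stretch.** The output is never below $d(s,v)$. Let $v\notin B(s)$ and fix a shortest $s$–$v$ path. Set $x_0=s$. While $v\notin B(x_i)$, let $x_{i+1}$ be the first later vertex of the path outside $B(x_i)$, and let $x_i'$ be its predecessor.

Put $g_i=d(x_i,x_{i+1})$, so that $\lambda(x_i)\le g_i$. By (3), both $\lambda(x_i')$ and $\lambda(x_{i+1})$ are at most $2g_i$. The walk $y(x_i),y(x_i'),y(x_{i+1})$ in $G'$ therefore has length at most
$$g_i+\lambda(x_i)+2\lambda(x_i')+\lambda(x_{i+1})\le8g_i.$$

Let $x_j$ be the last vertex defined, so $v\in B(x_j)$. Since $\lambda(s)\le d(s,v)$, every vertex of the path has $\lambda\le2d(s,v)$. The edge from $y(x_j)$ to $y(v)$ and the final term $\lambda(v)$ thus contribute at most $d(x_j,v)+6d(s,v)$. Altogether,
$$d_{G'}(s,y(v))+\lambda(v)\le14\,d(s,v),$$
and the output is at most $84\,d(s,v)$.

The total space is $\tilde O(m+nK^2)=\tilde O(m+n^{1+1/k})$, and the number of rounds is $O(k+\log\log n)$. ∎
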